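\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\def\A{{\mathcal{A}}}
\def\B{{\mathcal{B}}}
\def\E{{\mathcal{E}}}
\def\U{{\mathcal{U}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\DD{{\mathbf{D}}}
\def\tr{{\mathrm{tr}}}
\def\Alt{{\mathrm{Alt}}}
\def\Co{{\mathrm{Co}}}
\def\Suz{{\mathrm{Suz}}}

\title{Unitary structure on Fomin-Kirillov algebras, finite groups and the Leech lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the deformation of the Fomin-Kirillov quadratic algebra in which every generator has square one. A positive trace on it is constructed by a central limit argument. It attaches a finite group to every finite-dimensional subalgebra generated by the edges of a graph. For the algebra $\E_5$ of dimension $8294400,$ this group is the wreath product of Conway's group $\Co_0$ with $S_5,$ acting on $120$ copies of the Leech lattice. For the Dynkin diagram $E_7,$ it is an extension of $S_7$ by the sixfold cover of the sporadic Suzuki group. We deduce that only finitely many connected graphs containing the Dynkin diagram $E_6$ give finite-dimensional subalgebras.
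\end{abstract}

\section*{Introduction}
The quadratic algebra $\E_n$ of Fomin and Kirillov \cite{FK} is generated by the symbols $[ij]=-[ji],$ $1\leq i\not=j\leq n,$ subject to
\[ [ij]^2=0,\qquad [ij][kl]=[kl][ij],\qquad [ij][jk]+[jk][ki]+[ki][ij]=0 \]
for distinct indices. Its Dunkl elements generate the cohomology ring of the flag variety, and it maps onto the Nichols-Woronowicz algebra $\B_n$ of the symmetric group \cite{MS}, \cite{Ba}. Kirillov and Maeno \cite{KM} deformed the first relation and asked when the deformed algebra is represented by operators $f_{ij}+g_{ij}s_{ij}.$ For scalar coefficients depending on $x_i-x_j,$ the answer is given by elliptic functions and their degenerations. We consider the deformation $\E^1_n$ defined by $[ij]^2=1,$ and allow the coefficients to be matrices. In place of elliptic functions we then meet sporadic simple groups.

The algebras $\E_3,$ $\E_4,$ $\E_5$ have dimensions $12,$ $576,$ $8294400,$ while $\E_n$ has recently been proved to be infinite-dimensional for $n\geq 6$ \cite{A+}, \cite{Zh}. Blasiak, Liu and M\'esz\'aros \cite{BLM} studied the subalgebras $\E_G$ generated by the edges of a graph $G.$ They showed that $\E_G$ is finite-dimensional for Dynkin diagrams and cycles, and that it behaves in many ways like the nil-Coxeter algebra of a finite group. To our knowledge, no group playing this role for $\E_5,$ or for the diagrams of type $E,$ has been identified.

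Our first result produces the group. For every $n$ we construct a positive trace on $\E^1_n,$ which is faithful for $n\leq 5.$ In the resulting unitary representation the edges of $G$ generate a group $\Gamma_G,$ and we prove that it is finite whenever $\E_G$ is finite-dimensional.

Our main result determines this group for $\E_5.$ The ten brackets $[ij]\in\E^1_5$ generate the regular wreath product
\[ \Co_0\wr S_5=\Co_0^{120}\rtimes S_5, \]
where $\Co_0$ is the automorphism group of the Leech lattice $\Lambda.$ They act on $\Lambda$-valued functions on $S_5$ by operators $g_{ij}s_{ij}$ with coefficients in $\Co_0,$ and $\E_5$ is the associated graded algebra of the linear span of this group with respect to word length. Thus the number $24$ in
\[ \dim\E_5=(5!\cdot 24)^2 \]
is the rank of the Leech lattice. In the same way the Dynkin diagram $E_7$ gives the sporadic Suzuki group. Since the series of sporadic groups terminates, so does the series of finite-dimensional algebras of type $E.$

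The deformations $[ij]^2=p_{ij}$ go back to \cite{FK} and \cite{Po}. Flatness of such deformations is familiar from the lifting theory of pointed Hopf algebras, see \cite{GG}, and Heckenberger and Vendramin \cite{HV} studied their semisimplicity for $n=3.$ Our construction of the trace is modelled on the noncommutative central limit theorem of Speicher \cite{Sp}.

In Section 1 we construct the trace. In Section 2 we prove the finiteness of $\Gamma_G,$ and show that the 3-term relation produces elements of order three without fixed vectors. Section 3 contains the main theorem. In Section 4 we treat the diagrams of type $E.$

The identification of the groups depends on known dimensions of the algebras, some of which were found by computer, and on a theorem of Wales \cite{Wa} which rests on the classification of finite simple groups. No new machine computation is used. We do not obtain closed formulas for the coefficients $g_{ij},$ and we do not decide finite-dimensionality for the diagrams $E_9,$ $E_{10},$ $E_{11}.$

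\section{Unitary representation of quadratic algebra}
All algebras are over $\C.$ We write $\alpha=ij$ for the root $\epsilon_i-\epsilon_j$ and $s_\alpha$ for the corresponding transposition. Let $T$ be the free algebra on the symbols $[\alpha]=-[-\alpha].$ The group $S_n$ acts on $T.$ Besides the usual degree, $T$ has an $S_n$-degree, which is $s_\alpha$ for $[\alpha].$

\begin{dfn}{\rm The algebra $\E^1_n$ is the quotient of $T$ by the following relations, with distinct indices: \\
(i) $[ij]^2=1,$ \\
(ii) $[ij][kl]=[kl][ij],$ \\
(iii) $[ij][jk]+[jk][ki]+[ki][ij]=0.$ \\
For a graph $G$ with vertices in $\{1,\ldots,n\},$ the subalgebras of $\E_n$ and $\E^1_n$ generated by the edges of $G$ are denoted by $\E_G$ and $\E^1_G.$ We denote by $*$ the antilinear anti-automorphism of $\E^1_n$ fixing the generators.}
\end{dfn}

Put $\delta_{\alpha\beta}=\pm1$ if $\beta=\pm\alpha,$ and $\delta_{\alpha\beta}=0$ otherwise. The braided differential operators $D_\alpha$ and $\bar D_\alpha$ on $T$ send $1$ to $0$ and $[\beta]$ to $\delta_{\alpha\beta}.$ For $P$ of $S_n$-degree $w$ they satisfy
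\begin{align}
D_\alpha(PQ)&=D_\alpha(P)Q+s_\alpha(P)D_\alpha(Q), \label{D}\\
\bar D_\alpha(PQ)&=\bar D_\alpha(P)Q+P\bar D_{w^{-1}\alpha}(Q). \label{Dbar}
\end{align}
We use the following known facts.

(A) Both families annihilate the quadratic relators of $\E_n,$ so they act on $\E_n$ and on $\E^1_n.$ The operators $\bar D_\alpha$ on $\E_n$ satisfy the defining relations of $\E_n$ \cite[Section 3]{BLM}.

(B) A homogeneous element of degree $d$ vanishes in $\B_n$ if and only if it is annihilated by all products of $d$ operators $D_\alpha.$ The same holds with $\bar D_\alpha$ in place of $D_\alpha$ \cite{MS}, \cite[Section 3]{BLM}.

(C) One has $\E_n=\B_n$ for $n\leq5,$ and the dimensions are those given in the Introduction. The case $n=5$ is due to Gra\~na; see \cite{MS}, \cite{GG}.

(D) For a simply-laced Dynkin diagram $G,$ the dimension of $\E_G$ is the order of the Weyl group of $G$ divided by the index of connection \cite{BLM}. For $D_4,$ $D_5,$ $E_6,$ $E_7$ it equals $4!\cdot2,$ $5!\cdot4,$ $6!\cdot24,$ $7!\cdot288.$

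\begin{lem}\label{flat}
The associated graded algebra of $\E^1_n$ is $\E_n,$ and $\dim\E^1_G=\dim\E_G$ for every $G.$ If this dimension is finite, the monomials in the edges of $G$ span a finitely generated $\Z$-submodule of $\E^1_G.$
\end{lem}
{\it Proof.} We imitate the action of a Clifford algebra on the exterior algebra. Let $L_\alpha$ be left multiplication by $[\alpha]$ on $\E_n.$ By (\ref{Dbar}) we have $\bar D_\alpha L_\beta=\delta_{\alpha\beta}+L_\beta\bar D_{s_\beta\alpha}.$ Together with (A), this shows that the operators $L_\alpha+\bar D_\alpha$ satisfy (i) and (ii). They satisfy (iii) because $\bar D_{ij}L_{jk}=-L_{jk}\bar D_{ki},$ so that the mixed terms cancel in pairs.

Thus $\E^1_n$ acts on $\E_n.$ The map $P\mapsto P\cdot1$ sends a monomial to the same monomial plus terms of lower degree. Since the associated graded algebra of $\E^1_n$ is a quotient of $\E_n,$ it equals $\E_n,$ and this map is bijective. The operator $\bar D_\alpha$ sends a monomial to an integral combination of its subwords. Hence the map identifies the $\Z$-spans of the monomials in the edges of $G$ in $\E^1_n$ and in $\E_n.$ The remaining assertions follow.

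\begin{lem}\label{tensor}
Let $X_\alpha=-X_{-\alpha}$ and $Y_\alpha=-Y_{-\alpha}$ be two families of operators satisfying {\rm (ii)} and {\rm (iii)}. Assume that $S_n$ acts on the first space, with $wX_\alpha w^{-1}=X_{w\alpha}.$ Then $Z_\alpha=X_\alpha\otimes1+s_\alpha\otimes Y_\alpha$ satisfy {\rm (ii)} and {\rm (iii)}, and $Z_\alpha^2=X_\alpha^2\otimes1+1\otimes Y_\alpha^2.$
\end{lem}
{\it Proof.} The last formula follows from $s_\alpha X_\alpha=-X_\alpha s_\alpha,$ and (ii) is clear. In (iii), the terms quadratic in $Y$ cancel because $s_{ij}s_{jk}=s_{jk}s_{ki}=s_{ki}s_{ij}.$ The mixed terms are $(X_{ij}s_{jk}+s_{jk}X_{ki})\otimes Y_{jk}=0$ and its cyclic permutations.

\begin{thm}\label{trace}
For every $n\geq2$ there is a trace $\tau$ on $\E^1_n$ with $\tau(1)=1$ and the following properties. \\
{\rm (1)} $\tau(P^*P)\geq0$ for all $P.$ The value of $\tau$ on a monomial is rational, and it is zero if the $S_n$-degree is not the identity. \\
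{\rm (2)} The set $I=\{P\;|\;\tau(P^*P)=0\}$ is an $S_n$-graded two-sided ideal, stable under all $D_\alpha.$ \\
{\rm (3)} Monomials which are linearly independent in $\B_n$ are linearly independent modulo $I.$ In particular, $I=0$ for $n\leq5.$
\end{thm}
{\it Proof.} (1) Let $H$ be the Hilbert space of functions on the $S_n$-orbit of the point $(1,2,\ldots,n).$ Let $f_{ij}$ be multiplication by $c/(x_i-x_j),$ where $c>0$ is chosen so that $f_{ij}^2$ has mean value $1.$ Then $c^2$ is rational, and the $f_\alpha$ satisfy (ii) and (iii). By Lemma \ref{tensor}, so do the self-adjoint operators
\[ X^{(\nu)}_\alpha=\frac1{\sqrt\nu}\sum_{k=1}^\nu s_\alpha^{\otimes(k-1)}\otimes f_\alpha\otimes1^{\otimes(\nu-k)} \]
on $H^{\otimes\nu}.$ Let $S_n$ act diagonally on $H^{\otimes\nu},$ and let $\tr$ be the normalized trace. We claim that
\begin{equation}\label{limit}
\tau([\alpha_1]\cdots[\alpha_d]w):=\lim_{\nu\to\infty}\tr\bigl(X^{(\nu)}_{\alpha_1}\cdots X^{(\nu)}_{\alpha_d}w\bigr)
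\end{equation}
exists for every $w\in S_n.$

Expand the product as $\nu^{-d/2}$ times a sum over $(k_1,\ldots,k_d).$ Each term is a pure tensor, so its trace is a product over the $\nu$ positions. Suppose that the $k_i$ occupy $b$ distinct positions. The contribution of these positions depends only on the relative order of the $k_i,$ and is $c^d$ times a rational number. It vanishes if some position is occupied only once, since $\tr(f_\beta v)=0$ for all $v\in S_n.$ So we may assume $b\leq d/2.$

The unoccupied positions form $b+1$ intervals, possibly empty. All positions of an interval carry the same element of $S_n.$ This element is $s_{\alpha_1}\cdots s_{\alpha_d}w$ for the first interval and $w$ for the last. As $H$ is the regular representation, an interval contributes $1$ if it is empty or its element is the identity, and $0$ otherwise. For a given relative order, the number of contributing terms is therefore $\binom\nu b$ if all $b+1$ elements are the identity, and $O(\nu^{b-1})$ otherwise. Hence the limit (\ref{limit}) exists and is rational, and it vanishes unless $w=s_{\alpha_1}\cdots s_{\alpha_d}=1.$

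Thus $\tau$ is a positive trace on $T\rtimes S_n.$ By Lemma \ref{tensor}, $(X^{(\nu)}_\alpha)^2$ is the average of $\nu$ independent copies of $f_\alpha^2,$ so $\tr\bigl(((X^{(\nu)}_\alpha)^2-1)^2\bigr)=O(1/\nu).$ By the Cauchy-Schwarz inequality, $\tau$ vanishes on the ideal generated by $[\alpha]^2-1.$ It therefore descends to $\E^1_n\rtimes S_n.$

(2) By the same inequality, $I=\{P\;|\;\tau(QP)=0\mbox{ for all }Q\}.$ This is a two-sided ideal, and it is graded by (1). For $0\leq t\leq\pi/2$ put
\[ Z_\alpha(t)=\cos t\;[\alpha]\otimes1+\sin t\;s_\alpha\otimes[\alpha]. \]
We have
\[ X_\alpha^{(\nu+\mu)}=\sqrt{\tfrac{\nu}{\nu+\mu}}\;X_\alpha^{(\nu)}\otimes1+\sqrt{\tfrac{\mu}{\nu+\mu}}\;s_\alpha\otimes X_\alpha^{(\mu)}. \]
Letting $\nu,\mu\to\infty$ with $\nu/(\nu+\mu)\to\cos^2t,$ we obtain $(\tau\otimes\tau)(Q(Z(t)))=\tau(Q)$ for all $Q\in T.$

If $P\in T$ represents an element of $I,$ it follows that $P(Z(t))$ is a null vector of the semidefinite form given by $\tau\otimes\tau,$ for every $t.$ Its derivative at $t=0$ is then a null vector too. By (\ref{D}) this derivative is
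\[ \sum_{\alpha>0}s_\alpha\cdot D_\alpha(P)\otimes[\alpha]. \]
The elements $[\alpha],$ $\alpha>0,$ are orthonormal, so $D_\alpha(P)\in I.$

(3) Suppose that a nontrivial combination of such monomials lies in $I,$ and let $d$ be its top degree. By (B), some product of $d$ operators $D_\alpha$ sends it to a nonzero scalar. This contradicts (2) and $\tau(1)=1.$ The last assertion follows from (C) and Lemma \ref{flat}.

\section{Group generated by the brackets}
Let $G$ be a connected graph on $m$ of the vertices $1,\ldots,n.$ We write $S_m$ and $\Alt_m$ for the symmetric and alternating groups of its vertex set, and $M_k$ for the algebra of $k\times k$ matrices.

\begin{dfn}{\rm Let $\U_G$ be the image of $\E^1_G$ in $\E^1_n/I.$ The group generated by the elements $\pm[ij]\in\U_G,$ for the edges $ij$ of $G,$ is denoted by $\Gamma_G.$ The $S_n$-degree gives an exact sequence
\[ 1\rightarrow N_G\rightarrow\Gamma_G\rightarrow S_m\rightarrow1. \]
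The linear span of $N_G$ is denoted by $\A_G.$}
\end{dfn}
The algebra $\A_G$ is the identity component of $\U_G,$ and $\dim\U_G=m!\dim\A_G.$ When $\A_G$ is semisimple, conjugation by $\Gamma_G$ gives an action of $S_m$ on its simple factors.

\begin{thm}\label{finite}
{\rm (1)} If $\E_G$ is finite-dimensional, then $\Gamma_G$ is finite. In this case $\A_G$ is a product of matrix algebras, and $\dim\A_G\leq\dim\E_G/m!.$ \\
{\rm (2)} If $\Gamma_G$ is finite, then the image of $\E_G$ in $\B_n$ is finite-dimensional. \\
{\rm (3)} If $m\leq5,$ then $\U_G=\E^1_G,$ and $S_m$ permutes the simple factors of $\A_G$ transitively.
\end{thm}
{\it Proof.} (1) By Lemma \ref{flat}, the $\Z$-span of $\Gamma_G$ is finitely generated. The positive definite form $\tau(P^*Q)$ takes rational values on it, so this span is discrete in the finite-dimensional space $\U_G.$ All elements of $\Gamma_G$ have norm $1,$ hence $\Gamma_G$ is finite. The rest follows from Maschke's theorem and Lemma \ref{flat}.

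(2) This follows from Theorem \ref{trace} (3).

(3) First let $n=m,$ so that $I=0.$ Let $e$ be the sum of the primitive central idempotents of $\A_G$ in one $S_m$-orbit. It is central in $\E^1_G,$ and $\bar D_\alpha$ preserves $\E^1_G.$ Applying (\ref{Dbar}) to $e=e^2$ gives $\bar D_\alpha(e)=2e\bar D_\alpha(e),$ whence $\bar D_\alpha(e)=0$ for all $\alpha.$ By (B), (C) and Lemma \ref{flat}, $e$ is a scalar. This proves transitivity. It also shows that $\E^1_G$ has no proper nonzero $S_m$-graded ideal, so it maps injectively to $\E^1_n/I$ for every $n\geq m.$
\medskip

For complete graphs, Theorem \ref{finite} and the result $\dim\B_6=\infty$ of \cite{A+} show that $\Gamma_G$ is finite exactly when $m\leq5.$ We now look for generators of $N_G.$ For a triangle $a=[ij],$ $b=[jk],$ $c=[ki],$ we call $\omega=bcba$ a {\it triangle element}. For a claw $a=[il],$ $b=[jl],$ $c=[kl],$ we call $\omega=-(abcb)^2$ a {\it claw element}. Both have trivial $S_n$-degree.

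\begin{lem}\label{omega}
Every triangle or claw element satisfies
\[ \omega^2+\omega+1=0,\qquad a\omega a=\omega^{-1}. \]
In particular it is not a scalar. For a claw one has $aba=-bab,$ and $\omega$ is independent of the order of $a,b,c.$
\end{lem}
{\it Proof.} Suppose that invertible elements $u,v,w$ satisfy
\begin{equation}\label{three}
u+v+w=0,\qquad u^{-1}+v^{-1}+w^{-1}=0,
\end{equation}
and put $\omega=uv^{-1}.$ Then $1+\omega=-wv^{-1}$ and $1+\omega^{-1}=-vw^{-1}.$ Multiplying these gives $\omega^2+\omega+1=0,$ and then $vw^{-1}=\omega.$ For a triangle, (\ref{three}) holds with $(u,v,w)=(bc,ab,ca)$ by (iii).

For a claw we use the cyclic relations of \cite[Lemma 7.2]{FK}, cf.\ \cite[Lemma 3.2]{KM}, which we check in $\E^1_n.$ With $e=[jk],$ relation (iii) reads $bc=ce-eb.$ Hence $bcb=ceb-e=-cbc,$ and likewise for the other pairs. Since $e$ commutes with $a,$
\[ abca+bcab+cabc=(aca+cac)e-e(aba+bab)=0. \]
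Applying $*$ shows that (\ref{three}) holds with $(u,v,w)=(abca,bcab,cabc).$ Here $uv^{-1}=abc(aba)cb=-(abcb)^2.$ The equality $vw^{-1}=\omega$ gives invariance under cyclic permutation, and $bcb=-cbc$ gives invariance under the exchange of $b$ and $c.$ In both cases $a\omega a=\omega^{-1}$ is clear from the definition.

\begin{lem}\label{small}
Let $G$ be the Dynkin diagram $D_5,$ or a triangle with one pendant edge. Then $\A_G\cong M_2.$ The subgroups $\langle\omega\rangle\subset N_G$ with $\omega$ nonscalar and $\omega^2+\omega+1=0$ are conjugate in $N_G.$
\end{lem}
{\it Proof.} For $D_5$ we have $\dim\A_G=4$ by (D). Since $S_5$ cannot act transitively on four points, Theorem \ref{finite} (3) gives $\A_G\cong M_2.$

The second graph consists of a claw $a,b,c$ and the edge $e=[jk].$ In $\E_n$ we have $ea=ae,$ $eb=ce-bc$ and $ec=be+cb.$ Hence $\E_G=\E_{D_4}+\E_{D_4}e,$ so that $2<\dim\A_G\leq4.$ Suppose that $\A_G$ is commutative. The group $\Gamma_{D_4}$ maps onto $S_4,$ and its odd elements invert the claw element. So the stabilizer of a character of $\A_G$ lies in $\Alt_4.$ But $\Alt_4$ contains no subgroup of index $3$ or $4$ in $S_4.$ Thus $\A_G\cong M_2.$

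The elements $\omega$ in the statement lie in the finite group $N_G\cap SL_2(\C).$ Its Sylow $3$-subgroups are cyclic, so its subgroups of order $3$ are conjugate.
\medskip

By a {\it tripod} we mean a tree with at least five vertices, one of degree three and the others of degree at most two.

\begin{prop}\label{class}
Let $G$ be a tripod, or a complete graph with $m\geq4.$ Then $N_G$ is generated by $-1$ and a single $N_G$-conjugacy class of subgroups $\langle\omega\rangle$ with $\omega^2+\omega+1=0.$ On every finite-dimensional $\A_G$-module the two eigenvalues of $\omega$ have equal multiplicities.
\end{prop}
{\it Proof.} The group $S_m$ has the following presentation on the edges of a tree \cite{RTV}: the generators are involutions, disjoint edges commute, adjacent edges satisfy the braid relation, and $(abcb)^2=1$ for every claw. So for a tripod, $N_G$ is generated by $-1$ and the $\Gamma_G$-conjugates of the claw element $\omega.$ The edges of the claw invert $\omega,$ and the edges disjoint from it commute with $\omega.$ Each remaining edge forms a diagram $D_5$ with the claw. By Lemma \ref{small}, every generator of $\Gamma_G$ therefore preserves the $N_G$-class of $\langle\omega\rangle.$

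For the complete graph, $S_m$ is presented by the involutions $s_{ij},$ the commutation of disjoint ones, and $s_{jk}s_{ki}s_{jk}=s_{ij}.$ So $N_G$ is generated by $-1$ and the $\Gamma_G$-conjugates of the triangle elements. An edge is either disjoint from a given triangle, or lies together with it in a triangle with a pendant edge. As before, $\Gamma_G$ preserves the $N_G$-class of the subgroup generated by a triangle element. By Lemma \ref{small}, the triangles $ijk$ and $ijl$ both give the same class as the claw with center $i$ and ends $j,k,l.$ Hence all triangles give the same class.

The last assertion holds because $\omega$ is a nonscalar element of a unital subalgebra $M_2$ of $\A_G.$
\medskip

We need the following part of the classification of finite linear groups with quadratic elements. Its counterpart in characteristic $3$ is due to Chermak \cite{Ch}. The notation for groups, and the standard facts about them used below, are those of \cite{At}.

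\begin{thm}\label{wales} {\rm (Wales \cite{Wa})}
Let $k>8,$ and let $L\subset GL_k(\C)$ be a finite primitive group with an irreducible quasisimple normal subgroup $S.$ Suppose that $L$ contains an element of order $3$ with exactly two eigenvalues. Then $S$ acts in one of the following ways: \\
{\rm (a)} by a basic spin representation of $2.\Alt_r,$ where $k$ is a power of $2$; \\
{\rm (b)} by a Weil representation of $Sp_{2r}(3),$ where $k=(3^r\pm1)/2$; \\
{\rm (c)} by a Weil representation of $SU_r(2),$ where $3k=2^r-(-1)^r$ or $2^r+2(-1)^r$; \\
{\rm (d)} as $2.G_2(4)$ or $6.\Suz$ with $k=12,$ or as $\Co_0=2.\Co_1$ with $k=24.$
\end{thm}

\begin{prop}\label{sporadic}
Let $G$ be as in Proposition {\rm\ref{class}}, with $\E_G$ finite-dimensional. Let $V$ be a simple $\A_G$-module whose dimension $k$ is divisible by $12,$ and let $L$ be the image of $N_G$ in $GL(V).$ Then either $k=24$ and $L=\Co_0,$ or $k=12$ and $L=6.\Suz,$ or $k=12$ and $L/Z(L)\cong G_2(4).$
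\end{prop}
{\it Proof.} The group $L$ is finite and irreducible. The generators $\omega$ have order $3$ and no fixed vector, so they cannot permute the summands of a direct sum nontrivially. Hence $L$ is primitive. Clifford theory for its generalized Fitting subgroup gives
\[ V=V_0\otimes V_1\otimes\cdots\otimes V_s,\qquad s\geq1. \]
Here $V_0$ is a multiplicity space, and $V_1,\ldots,V_s$ are irreducible modules, of dimension at least $2,$ for the quasisimple components and the noncentral subgroups $O_p(L).$ They are permuted by $L.$

An element permuting three factors cyclically has trace of absolute value at most $k/4,$ whereas $\omega$ has trace $-k/2.$ So $L$ preserves each factor. An element of order $3$ which is nonscalar on two factors has three eigenvalues. Hence each $\omega$ is nonscalar on just one factor, and by Proposition \ref{class} this factor is the same for all generators. By irreducibility $V=V_1.$ As $k$ is not a prime power, $L$ has an irreducible quasisimple normal subgroup $S.$

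In the cases (a) and (b) of Theorem \ref{wales} the degree is prime to $3,$ and in the case (c) it is not divisible by $4.$ So we are in the case (d). These groups have outer automorphism groups of order at most $2,$ hence $\omega=\lambda g$ with $g\in S$ and $\lambda$ a root of unity. For $\Co_0,$ the trace of $g$ is real and that of $\omega$ is $-12,$ so $\lambda=\pm1$ and $\omega\in S.$ For $6.\Suz,$ the equality $\det\omega=1$ gives $\lambda^{12}=1,$ so $\omega=\omega^4=\lambda^4g^4\in S.$ Since $-1\in S,$ the proposition follows.

\section{Representation on the Leech lattice}
In this section $n=5$ and $G$ is the complete graph. We drop the subscript $G.$ Since $I=0,$ the group $\Gamma$ is the subgroup of the units of $\E^1_5$ generated by the brackets.

\begin{thm}\label{conway}
One has $\A\cong M_{24}^{120}$ and $N\cong\Co_0^{120}.$ The algebra $\E^1_5$ has a unique simple module. It is the complexification of a $\Gamma$-stable orthogonal sum of $120$ Leech lattices, indexed by $S_5,$ and $\Gamma$ acts on this sum as the full regular wreath product:
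\[ \Gamma\cong\Co_0\wr S_5. \]
\end{thm}

\begin{cor}\label{CM}
There exist functions $g_{ij}:S_5\rightarrow\Co_0$ such that the operators
\[ (\DD_{ij}F)(w)=g_{ij}(w)F(s_{ij}w) \]
on $\Lambda$-valued functions satisfy $\DD_{ji}=-\DD_{ij}$ and the relations {\rm (i)--(iii)}. They generate $\Co_0\wr S_5.$ The algebra $\E_5$ is the associated graded algebra of the linear span of this group, filtered by word length in the $\DD_{ij}.$
\end{cor}

{\it Proof of Theorem \ref{conway}.} By Theorem \ref{finite} (3) we have $\A\cong M_k^r,$ where $r$ divides $120.$ By (C) and Lemma \ref{flat},
\[ rk^2=8294400/120=2^9\cdot3^3\cdot5. \]
Hence $(r,k)=(30,48)$ or $(120,24).$ Proposition \ref{sporadic} excludes the first case. It shows that each of the $120$ irreducible representations $\rho_w$ of $\A$ maps $N$ onto $\Co_0.$ Thus $N$ is a subgroup of $\Co_0^{120}$ which projects onto every factor.

We claim that the $120$ induced maps $N\rightarrow\Co_1$ have distinct kernels. Suppose that those induced by $\rho_v$ and $\rho_w$ have the same kernel. Since $\Co_1$ has no outer automorphism, $\rho_v\cong\chi\otimes\rho_w$ for a linear character $\chi$ of $N.$ In both representations $-1$ has trace $-24,$ and each generator $\omega$ has trace $-12.$ Hence $\chi$ is trivial on the generators, and $v=w.$

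As $\Co_1$ is nonabelian and simple, the claim implies that $N$ maps onto $\Co_1^{120}.$ So $\Co_0^{120}$ is the product of $N$ and its center. Since $\Co_0$ is perfect, taking commutator subgroups gives $N=\Co_0^{120}.$

The group $S_5$ permutes the simple factors of $\A$ simply transitively. Let $V_1$ be a simple $\A$-module, and choose $\gamma_w\in\Gamma$ of $S_5$-degree $w$ for each $w.$ Then
\[ V=\E^1_5\otimes_{\A}V_1=\bigoplus_{w\in S_5}\gamma_wV_1 \]
is a sum of pairwise nonisomorphic simple $\A$-modules, permuted transitively by $\Gamma.$ Hence $V$ is simple. It is the only simple module, and it is faithful, since $(\dim V)^2=2880^2=\dim\E^1_5.$

Let $\Lambda\subset V_1$ be an $N$-stable Leech lattice. The sum $\bigoplus_w\gamma_w\Lambda$ is $\Gamma$-stable, and it is orthogonal for a $\Gamma$-invariant inner product. This embeds $\Gamma$ in $\Co_0\wr S_5.$ The image contains $\Co_0^{120}$ and maps onto $S_5,$ so it is the whole wreath product.
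\medskip

{\it Proof of Corollary \ref{CM}.} Identify $\gamma_w\Lambda$ with $\Lambda,$ and let $g_{ij}(w)$ be the action on $\Lambda$ of $\gamma_w^{-1}[ij]\gamma_{s_{ij}w}\in N.$ The last assertion is Lemma \ref{flat}.
\medskip

\noindent{\bf Example.} The same construction applies to $n=3$ and $n=4.$ For $n=3,$ the algebra $\A$ has dimension $2$ and is generated by a triangle element, so the coefficients $g_{ij}$ are sixth roots of unity. For $n=4$ we have $rk^2=24,$ and $k$ is even by Lemma \ref{small}. So $\A\cong M_2^6,$ and the coefficients are $2\times2$ matrices. For $n=5,$ Theorem \ref{conway} shows that the size of any matrix-valued solution on $S_5$ is a multiple of $24.$

\section{Subalgebras of type $E$}
Let $G$ be a tripod with claw $a,b,c$ and claw element $\omega.$ We denote by $a,a_1,a_2,\ldots$ and $b,b_1,\ldots$ the consecutive edges of the first two arms. The diagram $E_m$ is the tripod whose arms have $m-4,$ $2$ and $1$ edges. Put
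\[ J_1=J=\frac{\omega-\omega^{-1}}{\sqrt{-3}},\qquad J_{i+1}=a_iJ_ia_i,\qquad Y=b_1Jb_1, \]
whenever these edges exist. These are self-adjoint involutions in $\A_G,$ and $a,b,c$ anticommute with $J.$ Let $\A_a$ and $\A_b$ be the algebras $\A_{D_5}\cong M_2$ of the subgraphs $\{a,b,c,a_1\}$ and $\{a,b,c,b_1\}.$

\begin{lem}\label{clifford}
The elements $J_1,J_2$ generate $\A_a,$ and $J,Y$ generate $\A_b.$ There is a constant $\kappa$ with $0\leq\kappa<1$ such that
\[ J_iJ_j+J_jJ_i=2\kappa\quad(i\not=j),\qquad JY+YJ=2\kappa. \]
If the first arm has $l$ edges, the dimension of every finite-dimensional $\A_G$-module is divisible by $2^{[l/2]}.$
\end{lem}
{\it Proof.} The elements $J_1,J_2$ are traceless self-adjoint involutions in $M_2.$ So their anticommutator is a real scalar $2\kappa$ with $|\kappa|\leq1.$ If $J_2=\pm J_1,$ then $\langle\omega\rangle$ is normal in $\Gamma_{D_5},$ and $\A_a$ is commutative by Proposition \ref{class}, which is false. Hence $|\kappa|<1,$ and $J_1,J_2$ generate $\A_a.$ The assertions on $Y$ follow by symmetry.

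Conjugation by $a_1,\ldots,a_{l-1}$ defines an action of $S_l.$ Since $a_2,\ldots,a_{l-1}$ commute with $J,$ this action permutes $J_1,\ldots,J_l$ in the natural way. So all the anticommutators equal $2\kappa.$ The constant $\kappa$ is computed in $\E^1_{D_5},$ and does not depend on $l$ or $n.$ By Theorem \ref{trace},
\[ 0\leq\tau\bigl((J_1+\cdots+J_l)^2\bigr)=l+l(l-1)\kappa \]
for every $l,$ whence $\kappa\geq0.$ Thus the $J_i$ satisfy the relations of the Clifford algebra of a positive definite form of rank $l.$ This gives the last assertion.

\begin{lem}\label{E6}
One has $\A_{E_6}\cong M_2^6.$ The group $\Alt_4$ of the vertices of the claw permutes the six factors transitively.
\end{lem}
{\it Proof.} Let $Z$ be the group of even elements of $\Gamma_{E_6}$ commuting with $\omega.$ We first show that $\omega\in\pm[Z,Z].$

Let $P$ be the group of even elements of $\Gamma_{\{a,b,c,a_1\}}$ which centralize $\A_a.$ It is a normal subgroup. It contains $bc,$ because $bc$ commutes with $J$ and with $a_1.$ Since $bc$ maps to a $3$-cycle, $P$ maps onto $\Alt_5.$ The kernel consists of the scalars in $N_{D_5}\subset SL_2(\C),$ so it is $\{\pm1\}.$ Hence $bc\in\pm[P,P]\subset\pm[Z,Z].$ In the same way $ac$ centralizes $\A_b$ and lies in $\pm[Z,Z].$ Our claim now follows from
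\begin{equation}\label{word}
\omega=-\bigl((ac)(bc)^{-2}\bigr)^2.
\end{equation}

Consider an $S_6$-orbit of $r$ simple factors $M_k$ of $\A_{E_6}.$ Then $k$ is even, and $rk^2\leq24$ by (D). Suppose that $r\leq2.$ Then $Z$ preserves a factor $M_k.$ Each element of $Z$ acts on it as conjugation by a matrix $g,$ defined up to a scalar, which preserves the two eigenspaces $V_\pm$ of $\omega.$ These both have dimension $k/2,$ so $\det(g|V_+)/\det(g|V_-)$ defines a character of $Z,$ trivial on $-1.$ Its value on $\omega$ must be $1,$ which means that $3$ divides $k.$ This contradicts $k^2\leq24.$

Since $S_6$ has no subgroup of index $3,$ $4$ or $5,$ we get $r=6$ and $k=2.$ This orbit exhausts $\A_{E_6}.$ There are two transitive actions of $S_6$ on six points. In the natural one, $\Alt_4$ would preserve a factor $M_2.$ Both $\A_a$ and $\A_b$ map onto this factor, so $bc$ and $ac$ would act trivially on it. By (\ref{word}), $\omega$ would be central in it, which is false. So the action is the exotic one, with stabilizer $PGL_2(5),$ and $\Alt_4$ is transitive.

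\begin{thm}\label{suzuki}
One has $\U_{E_7}=\E^1_{E_7}$ and $\A_{E_7}\cong M_{12}^2.$ The group $N_{E_7}$ is the sixfold cover of the sporadic Suzuki group, so that there is an exact sequence
\[ 1\rightarrow6.\Suz\rightarrow\Gamma_{E_7}\rightarrow S_7\rightarrow1. \]
\end{thm}
{\it Proof.} Consider an $S_7$-orbit of $r$ simple factors $M_k$ of $\A_{E_7}.$ Then $k$ is even, and $rk^2\leq288$ by (D).

{\it Step 1: $k\not=2.$} For $X=J_2,J_3,Y$ put $X^\circ=(X-\kappa J)/\sqrt{1-\kappa^2}.$ This is a self-adjoint involution anticommuting with $J.$ Let $\pi=(1+J)/2,$ and consider
\[ u=\pi J_2^\circ\cdot Y^\circ\pi,\qquad v=\pi J_3^\circ\cdot Y^\circ\pi=a_2ua_2. \]
These are unitary elements of $\pi\A_{E_7}\pi,$ and $u$ lies in $\pi\A_{E_6}\pi\cong\C^6.$

Conjugation by $bc$ fixes $\pi J_2^\circ.$ It preserves the line $(1-\pi)\A_b\pi$ spanned by $Y^\circ\pi,$ and $(bc)^3=-1.$ So it multiplies $u$ by a cube root of unity. The same is true for $ac.$ Hence $u^3$ is invariant under $\Alt_4,$ and Lemma \ref{E6} gives $u^3=\varepsilon\pi$ for a scalar $\varepsilon.$ Then also $v^3=\varepsilon\pi.$

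In a factor $M_2$ of $\A_{E_7}$ the idempotent $\pi$ has rank one. There $u$ and $v$ become numbers, and $uv^*=\pi J_2^\circ J_3^\circ\pi$ becomes a cube root of unity. By Lemma \ref{clifford} its real part is
\[ \frac{\kappa-\kappa^2}{1-\kappa^2}=\frac\kappa{1+\kappa}\in[0,\tfrac12). \]
This is impossible.

{\it Step 2: $k=12.$} Now $k\geq4$ and $r\leq18.$ A subgroup of $S_7$ of index at most $18$ contains a conjugate of $\Alt_6.$ Hence some factor in the orbit is preserved by the group $\Alt_6$ of the subdiagram $E_6.$ The corresponding simple module contains the six simple $\A_{E_6}$-modules with equal multiplicities. So $12$ divides $k,$ and therefore $k=12$ and $r\leq2.$

{\it Step 3: exclusion of $G_2(4).$} Let $L$ be the image of $N_{E_7}$ in a factor $M_{12},$ and suppose that $L/Z(L)\cong G_2(4).$ The even part of $\Gamma_{E_6}$ acts on $M_{12}$ and normalizes $L.$ Its image in ${\rm Aut}(G_2(4))=G_2(4).2$ has $\Alt_6$ as a quotient, since it permutes the factors of $\A_{E_6}\subset M_{12}.$ The images of $N_{E_6}$ in these six factors are irreducible subgroups of $SL_2(\C),$ generated by $-1$ and elements of order $3.$ So they are all $SL_2(3),$ or all $SL_2(5).$

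In the first case, the commutator subgroup of $N_{E_6}$ gives a nontrivial $2$-subgroup of $G_2(4)$ whose normalizer involves $\Alt_6.$ By the Borel-Tits theorem this normalizer lies in a proper parabolic subgroup. But the only nonabelian composition factor of such a subgroup is $\Alt_5.$

In the second case, $N_{E_6}$ modulo its center is $\Alt_5^s$ for some $s.$ The group $SL_2(5)$ has two irreducible representations of degree $2,$ and twists by linear characters are excluded by the traces of the generators, as in Theorem \ref{conway}. Six distinct representations therefore require $s\geq3.$ But $5^3$ does not divide $|G_2(4)|=2^{12}\cdot3^3\cdot5^2\cdot7\cdot13.$

{\it Step 4.} By Proposition \ref{sporadic} we now have $L=6.\Suz.$ Its center acts by sixth roots of unity, so the representation is not isomorphic to its complex conjugate. Since $\tau$ is rational, the conjugate representation of $N_{E_7}$ also factors through $\A_{E_7}.$ These two representations reach the bound $288=2\cdot12^2.$ Hence $\A_{E_7}\cong M_{12}^2$ and $\U_{E_7}=\E^1_{E_7}.$ They have the same kernel in $N_{E_7},$ so $N_{E_7}\cong L.$

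\begin{thm}\label{Eseries}
Let $G$ be a tripod containing $E_7.$ If $\E_G$ is finite-dimensional, then every simple $\A_G$-module has dimension $12$ or $24,$ and $N_G$ acts on it as $6.\Suz$ or $\Co_0$ respectively. The algebra $\E_{E_m}$ is infinite-dimensional for $m\geq12.$
\end{thm}
{\it Proof.} By Theorem \ref{suzuki}, a simple $\A_G$-module has dimension divisible by $12,$ and the image of $N_G$ contains $6.\Suz.$ Since $|\Suz|>|G_2(4)|,$ the first assertion follows from Proposition \ref{sporadic}. For $m\geq12$ the long arm of $E_m$ has at least $8$ edges. By Lemma \ref{clifford} the dimension would then be divisible by $16,$ a contradiction.

\begin{cor}
Up to isomorphism, there are only finitely many connected graphs $G$ which contain the Dynkin diagram $E_6$ as a subgraph and have $\dim\E_G<\infty.$
\end{cor}
{\it Proof.} By \cite{FP}, the algebra $\E_6$ is, as a vector space, the tensor product of $\E_5$ and the algebra of the star with five edges. The latter is therefore infinite-dimensional by \cite{A+} or \cite{Zh}. So every vertex of $G$ has degree at most $4.$

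If a path with $8$ edges is attached by one end to any vertex of $E_6,$ the resulting tree contains $E_{12}.$ By Theorem \ref{Eseries}, every vertex of $G$ is thus within distance $7$ of a fixed subgraph $E_6.$ Together with the bound on the degrees, this bounds the number of vertices.

\end{document}
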